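\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\G}{\mathrm G}
\newcommand{\rH}{\mathrm H}
\newcommand{\T}{\mathrm T}
\newcommand{\rS}{\mathrm S}
\newcommand{\Y}{\mathrm Y}
\newcommand{\M}{\mathrm M}
\newcommand{\Z}{\mathrm Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\calt}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
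\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lra}{\longrightarrow}
\newcommand{\kbar}{\overline k}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title[Norm one groups in degree five]{Stable rationality for norm one groups of degree five}
\author{Claude}
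\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group $\SL_1(D)$ of a central division algebra of degree $5$ over an arbitrary field is a stably rational variety, and that $\SL_n(D)$ is rational for all $n\geq 2$. These groups were known to be retract rational. To do this, we construct a birational model of the minimal nilpotent orbit of $E_8$ which is equivariant for a subgroup of type $A_4\times A_4$, and then twist this model by $D$.

The same conclusions follow whenever the degree of $D$ divides $30$. As applications, we show that the stable birational type of a Merkurjev--Suslin norm variety at the prime $5$ depends only on its cohomology class, and that the $\SL_5$-character varieties of free groups are stably rational.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to settle the stable rationality problem for the special linear groups of division algebras of degree $5$. That is, given a central division algebra $D$ of degree $5$ over a field $k$, we show that the quintic hypersurface
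\[
\SL_1(D)=\{a\in D:\Nrd(a)=1\}
\]
becomes $k$-birational to an affine space after multiplication by an affine space. No assumption is made on $k$. The proof passes through the exceptional group $E_8$. Its main step is Theorem \ref{Thm: model}, which describes the minimal nilpotent orbit of $E_8$ birationally in terms of a $5\times 5$ matrix and five decomposable bivectors.

\subsection{Motivation: the rationality problem for group varieties}
Recall that a $k$-variety $X$ is \emph{rational} if it is $k$-birational to an affine space, and \emph{stably rational} if $X\times\A^n$ is rational for some $n$. It is \emph{retract rational} if the identity of some dense open subset of $X$ factors through an open subset of an affine space. Each of these properties implies the next.

Split reductive groups are rational, and it is a classical problem to decide which of their twisted forms are rational or stably rational; see \cite{Vos,CP}. The basic test case is $\SL_1(D)$. By a theorem of Voskresenski\u{\i} \cite[Chapter 6]{Vos}, its group of $R$-equivalence classes is the reduced Whitehead group $\SK_1(D)$. Platonov's algebras with $\SK_1(D)\neq 0$ \cite{Pla} therefore give simply connected groups which are not stably rational. On the other hand, Wang \cite{Wang} proved that $\SK_1$ vanishes in square-free degree, so this obstruction says nothing about algebras of prime degree.

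\subsubsection{Prior work}
The group $\SL_1(D)$ is rational when $D$ has degree $2$ or $3$ (Example \ref{Ex: small degree}). When the degree is divisible by $4$, Merkurjev \cite{Mer93,Mer06} proved that $\SK_1(D_K)\neq 0$ for some extension $K/k$, so that $\SL_1(D)$ is never stably rational. Suslin \cite{Sus} conjectured the same non-vanishing for every degree which is not square-free; see the recent preprint \cite{SK}.

In square-free degree, Wang's theorem leads to retract rationality. We refer to Gille \cite{Gil} and \cite[Theorem 11.3]{ABGV} for $\SL_n(D)$ with $n\geq 2$, and to Karpenko--Merkurjev \cite[Proposition 5.1]{KM13} for $\SL_1(D)$ in prime degree. The latter authors also computed the Chow ring of $\SL_1(D)$ and the motives of its smooth equivariant compactifications in prime degree \cite{KM14}. To our knowledge, stable rationality has not been decided for any division algebra of prime degree $p\geq 5$.

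\begin{Ex}\label{Ex: small degree}
The function field of a connected reductive group is the function field of its generic maximal torus, which is a torus over the function field of the variety of maximal tori. This last variety is rational by a theorem of Chevalley and Grothendieck, and every torus of dimension at most $2$ is rational \cite{Vos}. Hence $\SL_1(D)$ is rational in degrees $2$ and $3$.

The argument cannot be extended to degree $5$. There the generic torus is the norm one torus of a quintic extension with Galois group $S_5$, which is not stably rational by a theorem of Le Bruyn \cite{LB} (see also \cite{CK}).\qed
\end{Ex}

Two other questions about degree $5$ have recently been answered. Belmans and Van den Bergh \cite{BV} show that division algebras of degree $5$ are cyclic, and Belmans \cite{Bel} shows that the generic one has a rational center, strengthening a theorem of Bessenrodt and Le Bruyn \cite{BL}. Our main theorem does not depend on these results.

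\subsection{The main theorem}
We prove the following statement as Theorem \ref{Thm: main} and Corollary \ref{Cor: thirty}.

\begin{Thm}\label{Thm: main intro}
Let $k$ be any field and let $D$ be a central division $k$-algebra of degree $5$, or more generally of degree dividing $30$. Then
\begin{enumerate}
\item the variety $\SL_1(D)\times\A^{60}$ is $k$-rational, and
\item the variety $\SL_n(D)$ is $k$-rational for every $n\geq 2$.
\end{enumerate}
\end{Thm}

The content of the theorem lies in degree $5$; the passage to composite degrees is formal. Together with Merkurjev's theorem, it shows that for a central simple algebra $A$ of index at most $6$, the group $\SL_1(A)$ is stably rational if and only if the index is not $4$. We do not decide whether $\SL_1(D)$ is itself rational in degree $5$, and we do not treat prime degrees $p\geq 7$.

\subsection{The minimal orbit and its twisted forms}
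Our strategy is to find a variety $X$ with an action of $\GL_1(D)$ and a function $c:X\to\Gm$ satisfying $c(a\cdot m)=\Nrd(a)c(m)$, such that
\begin{enumerate}
\item\label{want1} $X$ is rational,
\item\label{want2} every fiber of $c$ which has a $k$-point is rational, and
\item\label{want3} up to a constant, $c$ is a reduced norm over the function field $k(X)$.
\end{enumerate}
Given this, a suitable fiber $X_0$ of $c$ is rational and $X\times\SL_1(D)$ is birational to $X_0\times \GL_1(D)$. Comparing two fibrations in this way is a standard device in the subject (cf. \cite{Mer96,CP}). The difficulty is to produce $X$.

Let $\G$ be the split group of type $E_8$. It has a subgroup $\rH=(\SL(V)\times\SL(W))/\mu_5$ with $\dim V=\dim W=5$, and its Lie algebra has a $\zz/5\zz$-grading with
\[
\fg_0=\Lie(\rH),\qquad \fg_1=V\otimes\wedge^2W.
\]
This is one of the gradings studied by Vinberg \cite{Vin}; see also \cite[Section 5]{LR}. The link it provides between $E_8$ and algebras of degree $5$ is familiar from the theory of the mod $5$ Rost invariant \cite{Che}. From the minimal nilpotent orbit $\calo\subset\fg$ we build a $60$-dimensional $\rH$-variety $\M$ with a map $c:\M\to\Gm$. Its fibers are affine line bundles over twisted forms of $\calo$.

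\begin{Thm}\label{Thm: model intro}
The variety $\M$ is $\rH$-equivariantly birational to the variety of pairs
\[
(x,y)\in\End(V)\times (V\otimes\wedge^2W)
\]
such that $x$ has distinct eigenvalues and the five components of $y$ along the eigenlines of $x$ are decomposable bivectors.
\end{Thm}

We take $X$ to be the twist of $\M$ by an $\rH$-torsor attached to $D$. Theorem \ref{Thm: model intro} then gives \eqref{want1}, while \eqref{want2} holds because a flag variety with a rational point is rational. Property \eqref{want3} comes from the fact that the twisted form of $\rH$ is anisotropic over every field which does not split $D$.

\begin{Rem}[Why degree five?]
The construction needs a grading of prime order $p$ on a simple Lie algebra whose degree zero part is semi-simple of maximal rank. By the theory of Borel and de Siebenthal, $p$ must then be a coefficient of the highest root. Thus $p\leq 5$, and $p=5$ occurs only for $E_8$. Larger primes will require another idea.
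\end{Rem}

\subsection{Outline}
Section \ref{Section: prelim} fixes conventions and proves a criterion for a rational function to be a reduced norm. Section \ref{Section: grading} describes the grading of $E_8$ and the equations of the minimal orbit that we need. We prove Theorem \ref{Thm: model intro} in Section \ref{Section: model}. Section \ref{Section: twist} twists the construction by $D$ and proves the main theorem in degree $5$. Finally, Section \ref{Section: applications} treats composite degrees and gives the applications to norm varieties and character varieties.

\section{Preliminaries}\label{Section: prelim}

\subsection{Varieties and twists}
We write $k$ for a field of arbitrary characteristic and $\kbar$ for an algebraic closure. A variety is a geometrically integral separated $k$-scheme of finite type. We write $X\sim X'$ if two varieties are $k$-birational. Torsors, quotients and cohomology are taken in the fppf topology; this only matters for $\mu_5$ in characteristic $5$. Torsors under $\Ga$, $\Gm$ and $\SL_n$ over a field are trivial.

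Suppose that $\rH$ is a smooth affine $k$-group and $\calt$ is an $\rH$-torsor over $k$. For a quasi-projective $\rH$-variety $X$, we denote by
\[
X_\calt=(\calt\times X)/\rH
\]
its twist by $\calt$. This is functorial for equivariant morphisms and compatible with products. A point of $\calt(K)$ identifies $X_\calt$ with $X$ over $K$.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] If $P$ is a parabolic $k$-subgroup of a connected reductive $k$-group $G$, then $G/P$ is $k$-rational \cite[Section 21]{Bor}.
\item[(F2)] If a diagonalizable group scheme $\mu$ acts on a smooth variety $X$, then the fixed point scheme $X^\mu$ is closed and smooth, with tangent spaces $(T_\eta X)^\mu$ \cite[Proposition A.8.10]{CGP}.
\item[(F3)] If $E/K$ is a finite separable field extension and $X$ is a rational quasi-projective $E$-variety, then $\Res_{E/K}(X)$ is $K$-rational. Indeed, Weil restriction preserves affine spaces and open immersions.
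\end{enumerate}

\subsection{Reduced norms}
Let $A$ be a central simple $k$-algebra. We write $\GL_1(A)$ for its group of units and $\SL_1(A)$ for the kernel of $\Nrd:\GL_1(A)\to\Gm$, and we set $\SL_n(A)=\SL_1(M_n(A))$. The subgroup $\Nrd(A^\times)\subset k^\times$ is generated by the norms from the finite extensions of $k$ which split $A$ (see \cite[Chapter 2]{GS}). In particular, it depends only on the Brauer class of $A$.

The next lemma is of a well-known type. We include the proof, since we need it in every characteristic.

\begin{Lem}\label{Lem: polynomial}
Let $D$ be a central division $k$-algebra of prime degree $p$, let $K=k(t_1,\ldots,t_n)$, and let $f\in K^\times$. Suppose that $p$ divides the order of $f$ along every prime divisor of $\A^n_k$ whose function field does not split $D$. Then
\[
f\in k^\times\cdot\Nrd(D_K^\times).
\]
\end{Lem}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. Set $K_0=k(t_1,\ldots,t_{n-1})$ and $t=t_n$, and write
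\[
f=f_0\prod_q q^{n_q},
\]
where $f_0\in K_0^\times$ and $q$ runs over the monic irreducible polynomials in $K_0[t]$.

If the field $L=K_0[t]/(q)$ does not split $D$, then $p\mid n_q$, so $q^{n_q}$ is the reduced norm of a scalar. If $L$ splits $D$, then $[L:K_0]=pr$ for some $r$, and $L$ embeds as a maximal subfield of $M_r(D_{K_0})$. Let $a$ be the image of $t$ under this embedding. Then $q$ is the reduced characteristic polynomial of $a$, so that $q=\Nrd(t-a)$ lies in $\Nrd(M_r(D_K)^\times)=\Nrd(D_K^\times)$. It follows that $f=f_0\Nrd(g)$ for some $g\in D_K^\times$.

Now let $\Delta\subset\A^{n-1}$ be a prime divisor such that $k(\Delta)$ does not split $D$, and let $v$ be the valuation of $K$ attached to $\Delta\times\A^1$. The algebra $D$ remains a division algebra over the residue field $k(\Delta)(t)$, so the degree $p$ form $\Nrd$ has no non-trivial zero over that field. Hence $v(\Nrd(g))$ is $p$ times the minimal valuation of the coordinates of $g$ in a $k$-basis of $D$. As $p\mid v(f)$, we get $p\mid v(f_0)$. The induction hypothesis therefore applies to $f_0$.
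\end{proof}

\section{The grading and the minimal orbit}\label{Section: grading}
In this section, we fix notation for the split group of type $E_8$ and record a family of quadratic equations satisfied by its minimal nilpotent orbit.

\subsection{The root system}
Set $[5]=\{1,\ldots,5\}$. Let $\ep_1,\ldots,\ep_5$ and $\de_1,\ldots,\de_5$ span two orthogonal Euclidean spaces of dimension $4$, with $\sum_i\ep_i=\sum_a\de_a=0$ and
\[
(\ep_i,\ep_j)=(\de_i,\de_j)=\begin{cases}4/5&: i=j,\\ -1/5&: i\neq j.\end{cases}
\]
For $I,J\subset[5]$, write $\ep_I=\sum_{i\in I}\ep_i$ and $\de_J=\sum_{a\in J}\de_a$. The root system $\Phi$ of type $E_8$ consists of the $40$ vectors $\ep_i-\ep_j$ ($i\neq j$) and $\de_a-\de_b$ ($a\neq b$), together with the $200$ vectors
\begin{equation}\label{eqn: roots}
\ep_I+\de_J,\qquad (|I|,|J|)\in\{(1,2),(2,4),(3,1),(4,3)\}.
\end{equation}
Let $\G$ be the split $k$-group with maximal torus $\T$ and root system $\Phi$. We identify both the characters and the cocharacters of $\T$ with the unimodular lattice $\zz\Phi$. Let $\fg=\Lie(\G)$, and fix a Chevalley basis with root vectors $X_\al$ and coroots $h_\al=[X_\al,X_{-\al}]$. Dividing the Killing form of the Chevalley $\zz$-form by $60$ gives a $\G$-invariant symmetric bilinear form $\ka$ on $\fg$ with
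\[
\ka(X_\al,X_{-\al})=1,\qquad \ka(h_\al,h_\be)=(\al,\be).
\]
It is non-degenerate in every characteristic.

\subsection{The subgroup of type $A_4\times A_4$}
Let $\rH\supset\T$ be the semi-simple subgroup with roots $\ep_i-\ep_j$ and $\de_a-\de_b$. Let $V$ and $W$ be vector spaces with bases $v_1,\ldots,v_5$ and $w_1,\ldots,w_5$, of weights $\ep_i$ and $\de_a$. By \eqref{eqn: roots},
\begin{equation}\label{eqn: H}
\rH=(\SL(V)\times\SL(W))/\{(\zeta,\xi)\in\mu_5\times\mu_5:\zeta\xi^2=1\}.
\end{equation}
Each of the two factors embeds in $\rH$ as a normal subgroup, and $\rH/\SL(W)=\PGL(V)$. The center of $\rH$ is the center $\mu\simeq\mu_5$ of $\SL(V)$. It defines a grading
\[
\fg=\fg_0\oplus\fg_1\oplus\fg_2\oplus\fg_3\oplus\fg_4,
\]
where $\zeta\in\mu$ acts on $\fg_r$ by $\zeta^r$. We write $e^{(r)}$ for the component of $e$ in $\fg_r$. Here $\fg_0=\Lie(\rH)$, and for $r\neq 0$ the space $\fg_r$ is spanned by the root vectors \eqref{eqn: roots} with $|I|=r$.

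A representation with the character of a minuscule representation is isomorphic to it. Thus for fixed $J$ the vectors $X_{\ep_I+\de_J}$ span an $\SL(V)$-module isomorphic to $\wedge^{|I|}V$, and we may fix an isomorphism of $\rH$-modules
\[
\fg_1\simeq V\otimes\wedge^2W.
\]

Let $\rS\subset\SL(V)$ be the diagonal torus. For a character $\chi$ of $\rS$, we write $e_\chi$ for the component of $e$ of weight $\chi$. The weights of $\rS$ on $\fg$ are the roots $\ep_i-\ep_j$, which have multiplicity one, and the characters $\ep_I$ for the non-empty subsets $I\subset[5]$. These are pairwise distinct, and $\ep_{[5]}=0$. We abbreviate $e_I=e_{\ep_I}$, so that $e^{(1)}=\sum_i e_{\{i\}}$.

\subsection{The minimal orbit}
Let $\Y\subset\PP(\fg)$ be the $\G$-orbit of the highest root line. It is a flag variety of dimension $57$. Its $\T$-fixed points are the lines $[X_\al]$, and the weights of $\T$ on its tangent spaces at these points are roots. Let $\calo\subset\fg\setminus\{0\}$ be the punctured cone over $\Y$. This is the $\G$-orbit of any root vector. It is a $\Gm$-torsor over $\Y$, and its closure is $\overline{\calo}=\calo\cup\{0\}$.

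The following equations are a form of the identity defining extremal elements of a Lie algebra \cite{CSUW}.

\begin{Lem}\label{Lem: quadrics}
Let $\nu$ be a cocharacter of $\rS$ with derivative $h\in\fg$, and let $\chi$ be a character of $\rS$ with $\la\chi,\nu\ra=0$. For every $k$-algebra $R$ and every $e\in\calo(R)$, we have
\begin{equation}\label{eqn: quadrics}
\ka(e,h)\,e_\chi+\sum_{\la\psi,\nu\ra>0}\la\psi,\nu\ra\,[e_\psi,e_{\chi-\psi}]=0,
\end{equation}
where $\psi$ runs over the characters of $\rS$.
\end{Lem}

\begin{proof}
Suppose first that $R=k=\cc$. Then
\[
[e,[e,u]]=-2\ka(e,u)\,e\qquad\text{for all }u\in\fg.
\]
Indeed, by invariance it suffices to take $e=X_\al$, and then the identity is checked on the Chevalley basis. Take $u=h$ and compare the components of weight $\chi$. Since $\la\chi-\psi,\nu\ra=-\la\psi,\nu\ra$, the left-hand side gives
\[
\sum_\psi\la\psi,\nu\ra[e_\psi,e_{\chi-\psi}].
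\]
The terms indexed by $\psi$ and $\chi-\psi$ are equal, so dividing by $2$ yields \eqref{eqn: quadrics}.

In general, the left-hand side of \eqref{eqn: quadrics} is a polynomial in $e$ with integer coefficients. Evaluating it on $\Ad(g)X_\al$ gives a vector of regular functions on the Chevalley group scheme over $\zz$, which vanish at all complex points. That scheme is smooth over $\zz$, so these functions are zero. Hence \eqref{eqn: quadrics} holds on $\calo(\kbar)$, and therefore on the reduced scheme $\calo$.
\end{proof}

\section{A birational model of the minimal orbit}\label{Section: model}
In this section, we define the variety $\M$ and prove Theorem \ref{Thm: model intro}. The point is that the equations \eqref{eqn: quadrics} recover a general element of $\calo$ recursively from its projections to $\fsl(V)^\ast$ and $\fg_1$.

\subsection{The two varieties}
The trace form gives a surjection $\End(V)\to\fsl(V)^\ast$ whose kernel consists of the scalars. Thus
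\[
\tO=\{(e,x)\in\calo\times\End(V):\tr(xu)=\ka(e,u)\text{ for all }u\in\fsl(V)\}
\]
is an $\rH$-equivariant $\Ga$-torsor over $\calo$, of dimension $59$. Working with $\tO$ rather than $\calo$ lets us treat characteristic $5$ along with the others.

\begin{Def}
We set
\[
\M=(\tO\times\Gm)/\mu,\qquad\text{where}\quad\zeta\cdot(e,x,t)=(\Ad(\zeta)e,\,x,\,\zeta^{-1}t).
\]
We write $[e,x,t]$ for the image of $(e,x,t)$, and define $c:\M\to\Gm$ by $c[e,x,t]=t^5$.
\end{Def}

The action of $\mu$ is free, so $\M$ is a quasi-projective variety of dimension $60$. The $\mu$-torsor $\tO\times\Gm\to\M$ is the pull-back along $c$ of the fifth power map of $\Gm$. The group $\rH\times\Gm$ acts on $\M$, and $c$ is $\rH$-invariant. The subgroup $\{(\zeta,\zeta^{-1})\}$ acts trivially, so we obtain an action of
\[
\GL(V)=(\SL(V)\times\Gm)/\mu
\]
on $\M$. It satisfies
\begin{equation}\label{eqn: semi-invariant}
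c(a\cdot m)=\det(a)\,c(m).
\end{equation}
The action map $\GL(V)\times\M\to\M$ is $\rH$-equivariant, where $\rH$ acts on $\GL(V)$ by conjugation through $\PGL(V)$.

Now let $U\subset\End(V)$ be the open subset of endomorphisms with five distinct eigenvalues. Let $C\subset\wedge^2W$ be the cone of decomposable bivectors, that is, the affine cone over the Grassmannian of planes in $W$. It is a rational variety of dimension $7$.

\begin{Def}
Let $\Z\subset U\times(V\otimes\wedge^2W)$ be the closed subscheme of pairs $(x,y)$ such that, on writing $y=\sum_i u_i\otimes\omega_i$ with $u_1,\ldots,u_5$ an eigenbasis of $x$, every $\omega_i$ lies in $C$.
\end{Def}

Eigenbases exist \'etale-locally on $U$, and the condition does not depend on the choice of one. Thus $\Z\to U$ is an \'etale-locally trivial fibration with fiber $C^5$. In particular, $\Z$ is an $\rH$-variety of dimension $25+35=60$.

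Consider the $\rH$-equivariant morphism
\begin{align*}
\pi:\M&\lra\End(V)\times(V\otimes\wedge^2W)\\
[e,x,t]&\longmapsto(x,\,te^{(1)}),
\end{align*}
and let $\M^\circ\subset\M$ be the $\rH$-stable open subset where $x\in U$.

\begin{Thm}\label{Thm: model}
The open subset $\M^\circ$ is non-empty, and $\pi$ induces a birational morphism $\M^\circ\to\Z$.
\end{Thm}

The proof occupies the rest of this section.

\subsection{Dominance}
We begin with the first assertion.

\begin{Lem}\label{Lem: dominant}
The projection $\tO\to\End(V)$ is dominant. In particular, $\M^\circ\neq\emptyset$.
\end{Lem}

\begin{proof}
It suffices to show that the map $\calo\to\fsl(V)^\ast$ given by $e\mapsto\ka(e,-)$ is dominant. Its differential at $e$ sends $[z,e]$ to the linear form $u\mapsto\ka(z,[e,u])$. Since $\ka$ is non-degenerate, the differential is surjective as soon as no non-zero $u\in\fsl(V)$ commutes with $e$. We construct such an element $e$.

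Let $\theta=\de_1-\de_2$, and let $\fg=\bigoplus_{j=-2}^2\fg(j)$ be the grading defined by this coroot. Then $\fsl(V)\subset\fg(0)$. If $\ga$ is a root with $(\ga,\theta)=1$, then $\ga-\theta$ is a root of degree $-1$, and its root subgroup sends $X_\theta$ to $X_\theta\pm sX_\ga$. Taking a product of such elements, we find for every $z\in\fg(1)$ a point
\[
e=X_\theta+z+(\text{terms of degree}\leq 0)
\]
of $\calo$. Any $u\in\fsl(V)$ which commutes with $e$ also commutes with $z$.

The space $\fg(1)$ contains the root spaces \eqref{eqn: roots} with $1\in J$ and $2\notin J$. There are three such sets $J$ of size $2$, three of size $3$, and one of size $4$. Hence $\fg(1)$ contains the $\SL(V)$-module
\[
V^{\oplus 3}\oplus(V^\ast)^{\oplus 3}\oplus\wedge^2V.
\]
We take $z=(v_1,v_2,v_3;\,v_3^\ast,v_4^\ast,v_5^\ast;\,v_4\wedge v_5)$. If $u$ annihilates $z$, then $u$ kills $v_1,v_2,v_3$ and has image in the span of $v_1,v_2$. The remaining condition $uv_4\wedge v_5+v_4\wedge uv_5=0$ then forces $uv_4=uv_5=0$. Thus $u=0$.
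\end{proof}

\subsection{Diagonal points}
Let $\fd\subset U$ be the variety of diagonal matrices $\diag(\lam_1,\ldots,\lam_5)$ with all differences $\lam_i-\lam_j$ ($i\neq j$) invertible. We call a point $(e,x)\in\tO(R)$ \emph{diagonal} if $x\in\fd(R)$. Write $h_{ij}=h_{\ep_i-\ep_j}$. Applying the definition of $\tO$ to the off-diagonal elementary matrices and to $h_{ij}$, we see that a diagonal point satisfies
\begin{equation}\label{eqn: diagonal}
e_{\ep_i-\ep_j}=0\quad\text{and}\quad\ka(e,h_{ij})=\lam_i-\lam_j\qquad\text{for all }i\neq j.
\end{equation}
In particular, $e=\sum_Ie_I$, where $I$ runs over the non-empty subsets of $[5]$.

\begin{Lem}\label{Lem: decomposable}
Suppose that $(e,x)\in\tO(\kbar)$ is diagonal, and write $e^{(1)}=\sum_iv_i\otimes\omega_i$. Then every $\omega_i$ is decomposable.
\end{Lem}

\begin{proof}
We work over $\kbar$. Fix $i,a\in[5]$. Let $W_a\subset W$ be the span of the $w_b$ with $b\neq a$, and let $\omega\in\wedge^2W_a$ be obtained from $\omega_i$ by deleting the terms which involve $w_a$. By the Pl\"ucker relations, it is enough to show that the Pfaffian of $\omega$ vanishes for all $i$ and $a$.

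We first claim that $v_i\otimes\omega\in\overline{\calo}$. Partition $[5]\setminus\{a\}$ into two pairs $J_1$ and $J_2$, and set
\[
\al=\ep_i+\de_{J_1},\qquad\be=\ep_i+\de_{J_2},\qquad\nu=\al+\be=2\ep_i-\de_a.
\]
The roots $\al$ and $\be$ are orthogonal. Writing $1_I$ for the indicator function of $I$, we have
\[
(\ep_I+\de_J,\nu)=2\cdot 1_I(i)-1_J(a)-\frac{2|I|-|J|}{5}.
\]
For the roots \eqref{eqn: roots}, the fraction is $0$ if $|I|\leq 2$ and $1$ otherwise. It follows that $(\ga,\nu)\leq 2$ for every root $\ga$, with equality exactly for
\[
\ep_i-\ep_j\quad(j\neq i),\qquad \ep_i+\de_J\quad(|J|=2,\ a\notin J),\qquad\ep_i+\ep_j-\de_a\quad(j\neq i).
\]
The projection $e'$ of $e$ to the sum of these root spaces is the limit of $s^{2}\Ad(\nu(s^{-1}))e$ as $s\to 0$, so $e'\in\overline{\calo}$. By \eqref{eqn: diagonal}, the first family of roots does not contribute to $e'$. The cocharacter $5\ep_i$ has weight $4$ on the second family and weight $3$ on the third. A second limit now shows that the projection of $e'$ to the second family lies in $\overline{\calo}$. This projection is $v_i\otimes\omega$, which proves the claim.

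Suppose that the Pfaffian of $\omega$ is non-zero. Then the orbit of $\omega$ under the Levi subgroup $\GL(W_a)$ of $\SL(W)$ is dense in $\wedge^2W_a$. Hence $\overline{\calo}$ contains $v_i\otimes\wedge^2W_a$, and so $\Y$ contains the line through $[X_\al]$ and $[X_\be]$. The torus $\T$ acts on the tangent space of this line at $[X_\al]$ by $\be-\al$. But $(\be-\al,\be-\al)=4$, so $\be-\al$ is not a root. This is a contradiction.
\end{proof}

\begin{Lem}\label{Lem: recursion}
There exist morphisms $\rho:\fd\times\fg_1\to\fg$ and $f:\fd\times\fg_1\to\A^1$, with $f$ homogeneous of degree $5$ in the second variable, such that
\[
e=\rho(x,e^{(1)})\qquad\text{and}\qquad f(x,e^{(1)})=1
\]
for every $k$-algebra $R$ and every diagonal point $(e,x)\in\tO(R)$.
\end{Lem}

\begin{proof}
Let $I\subset[5]$ contain two distinct elements $i$ and $j$; we allow $I=[5]$. Apply Lemma \ref{Lem: quadrics} with $\chi=\ep_I$ and $\nu=\ep_i-\ep_j$. By \eqref{eqn: diagonal}, a non-zero term of the sum must have $\psi=\ep_A$ and $\chi-\psi=\ep_B$ for some subsets $A,B\subset[5]$. The condition $\la\psi,\nu\ra>0$ says that $i\in A$ and $j\notin A$, and then $\la\psi,\nu\ra=1$. Thus $\la\ep_B,\nu\ra=-1$, so that $j\in B$ and $i\notin B$. The relation $\ep_A+\ep_B=\ep_I$ means that the function $1_A+1_B-1_I$ is constant. It vanishes at $i$, so $I$ is the disjoint union of $A$ and $B$. Equation \eqref{eqn: quadrics} therefore reads
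\begin{equation}\label{eqn: recursion}
(\lam_j-\lam_i)\,e_I=\sum_{\substack{I=A\sqcup B\\ i\in A,\ j\in B}}[e_A,e_B].
\end{equation}

We now define morphisms $\rho_I:\fd\times\fg_1\to\fg$ by induction on $|I|$. Set $\rho_{\{i\}}(x,y)=y_{\{i\}}$. If $|I|\geq 2$ and $i<j$ are the two smallest elements of $I$, set
\[
\rho_I=\frac{1}{\lam_j-\lam_i}\sum_{\substack{I=A\sqcup B\\ i\in A,\ j\in B}}[\rho_A,\rho_B].
\]
Then $\rho_I(x,y)$ is homogeneous of degree $|I|$ in $y$. By \eqref{eqn: recursion}, we have $e_I=\rho_I(x,e^{(1)})$ at every diagonal point. We take
\[
\rho=\sum_I\rho_I\qquad\text{and}\qquad f=\frac{\ka(\rho_{[5]},h_{12})}{\lam_1-\lam_2}.
\]
The first assertion is clear. The second follows from \eqref{eqn: diagonal}, since $h_{12}$ has $\rS$-weight zero and so $\ka(e_{[5]},h_{12})=\ka(e,h_{12})$.
\end{proof}

\subsection{Birationality}

\begin{proof}[Proof of Theorem \ref{Thm: model}]
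By Lemma \ref{Lem: dominant}, $\M^\circ$ is a variety of dimension $60$. Every element of $U(\kbar)$ is $\SL(V)(\kbar)$-conjugate to a diagonal matrix. Lemma \ref{Lem: decomposable} and the equivariance of $\pi$ thus show that $\pi$ maps $\M^\circ$ into $\Z$.

We claim that $\M^\circ\to\Z$ is a monomorphism of schemes. Let $m,m'\in\M^\circ(R)$ have the same image $(x,y)$. The equality $m=m'$ may be checked after a faithfully flat extension of $R$, and after translating both points by an element of $\SL(V)(R)$. We may therefore assume that $x\in\fd(R)$ and that
\[
m=[e,x,t],\qquad m'=[e',x,t'],\qquad y=te^{(1)}=t'{e'}^{(1)}.
\]
Lemma \ref{Lem: recursion} gives
\[
t^5=f(x,y)={t'}^5.
\]
Hence $t'/t\in\mu(R)$, and changing the representative of $m'$ we may assume that $t=t'$. Then $e^{(1)}={e'}^{(1)}$, and the same lemma gives $e=e'$. This proves the claim.

In particular, $\M^\circ\to\Z$ is injective. Both varieties have dimension $60$, so it is dominant. Its generic fiber is a non-empty scheme mapping monomorphically to $\mathrm{Spec}\,k(\Z)$, hence equals $\mathrm{Spec}\,k(\Z)$. The morphism is therefore birational.
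\end{proof}

\begin{Rem}
An element $y\in V\otimes\wedge^2W$ is an alternating $5\times 5$ matrix of linear forms on $V^\ast$. For general $y$, its $4\times 4$ Pfaffians cut out a genus one curve of degree $5$ \cite{Fis}. The condition $(x,y)\in\Z$ says that these Pfaffians vanish on the five eigenlines of the transpose of $x$. A related appearance of the variety $\Y$ is the work of Serganova and Skorobogatov \cite{SS} on universal torsors over del Pezzo surfaces of degree $1$. Our proofs do not use either interpretation.
\end{Rem}

\section{Twisted forms and stable rationality}\label{Section: twist}
We now fix a central division $k$-algebra $D$ of degree $5$. Note that $k$ is infinite by Wedderburn's theorem. In this section, we twist $\M$ by a torsor attached to $D$ and verify the three properties listed in the introduction.

\subsection{The torsor attached to $D$}
The index of $D^{\otimes 2}$ divides $5$, so there is a central simple algebra $D'$ of degree $5$ with $[D']=2[D]$ in $\Br(k)$.

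\begin{Lem}\label{Lem: torsor}
There is an $\rH$-torsor $\calt$ over $k$ such that $\End(V)_\calt\simeq D$ and $\End(W)_\calt\simeq D'$. It is trivial over every extension of $k$ which splits $D$.
\end{Lem}

\begin{proof}
By \eqref{eqn: H}, the central extension
\[
1\lra\mu\lra\rH\lra\PGL(V)\times\PGL(W)\lra 1
\]
is the push-out of the extension $\SL(V)\times\SL(W)$ along $(\zeta,\xi)\mapsto\zeta\xi^2$. The obstruction to lifting the class of $(D,D')$ to $H^1(k,\rH)$ is therefore
\[
[D]+2[D']=5[D]=0\in H^2(k,\mu_5)\subset\Br(k).
\]
This gives $\calt$. If $K$ splits $D$, then $\calt_K$ has trivial image in $H^1(K,\PGL(V))$. It thus comes from $H^1(K,\SL(W))$, which is trivial.
\end{proof}

Fix such a torsor $\calt$. The twist of $\GL(V)$ is $\GL_1(D)$, so this group acts on $\M_\calt$. The $\rH$-invariant function $c$ induces a function $c:\M_\calt\to\Gm$, and \eqref{eqn: semi-invariant} becomes
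\begin{equation}\label{eqn: twisted semi-invariant}
c(a\cdot m)=\Nrd(a)\,c(m).
\end{equation}
Since $\mu$ is central in $\rH$, we have $\M_\calt=(\tO_\calt\times\Gm)/\mu$. We also have a grading $\fg_\calt=\bigoplus_r\fg_{r,\calt}$ and a closed subvariety $\Y_\calt\subset\PP(\fg_\calt)$.

\subsection{Rationality of the total space and the fibers}

\begin{Prop}\label{Prop: total}
The variety $\M_\calt$ is $k$-rational.
\end{Prop}

\begin{proof}
Birationality of a morphism may be checked after extending the base field. Theorem \ref{Thm: model} thus gives $\M_\calt\sim\Z_\calt$. The variety $\Z_\calt$ maps onto the open subset $U_\calt$ of the affine space $D$. Let $K=k(U_\calt)$, a purely transcendental extension of $k$, and let $x\in D_K$ be the generic element. It suffices to show that the generic fiber
\[
\Z_x\subset N:=\fg_{1,\calt}\otimes_kK
\]
is $K$-rational.

The subalgebra $E=K[x]\subset D_K$ is a separable field extension of degree $5$, and it splits $D$. Choose a point of $\calt(E)$, as we may by Lemma \ref{Lem: torsor}. It identifies $N\otimes_KE$ with $V_E\otimes\wedge^2W_E$, and $x$ with an endomorphism of $V_E$. The generator of $E$ is a simple eigenvalue of this endomorphism. Projecting to its eigenline along the other eigenspaces, and choosing a basis of that line, we obtain an $E$-linear map
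\[
p:N\otimes_KE\lra\wedge^2W_E.
\]
By adjunction, $p$ defines a $K$-morphism $N\to\Res_{E/K}(\wedge^2W_E)$.

Over a separable closure of $K$, this morphism is the product of the five conjugates of $p$. Any two points of $\calt$ differ by an element of $\rH$. In a fixed trivialization of $\calt$, the conjugates of $p$ are therefore the five maps
\[
\sum_ju_j\otimes\omega_j\longmapsto\omega_i,
\]
where $u_1,\ldots,u_5$ is an eigenbasis of $x$, each followed by a non-zero scalar and an element of $\SL(W)$. These last operations preserve $C$. Hence $N\to\Res_{E/K}(\wedge^2W_E)$ is an isomorphism, and it carries $\Z_x$ onto $\Res_{E/K}(C_E)$. This variety is $K$-rational by (F3).
\end{proof}

\begin{Prop}\label{Prop: fiber}
Let $c_0\in k^\times$, and let $\M_0\subset\M_\calt$ be the fiber of $c$ over $c_0$. Then $\M_0$ is a variety, and it is $k$-rational if $\M_0(k)\neq\emptyset$.
\end{Prop}

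\begin{proof}
The fiber $\M_0$ is the twist of $\tO_\calt$ by the $\mu$-torsor $\{t^5=c_0\}$. As $\mu$ is central in $\rH$, the contracted product of this torsor with $\calt$ is an $\rH$-torsor $\calt_0$, and $\M_0\simeq\tO_{\calt_0}$. The maps
\[
\tO_{\calt_0}\lra\calo_{\calt_0}\lra\Y_{\calt_0}
\]
are a $\Ga$-torsor and a $\Gm$-torsor, so $\M_0\sim\Y_{\calt_0}\times\A^2$. A $k$-point of $\M_0$ gives a $k$-point of $\Y_{\calt_0}$. This identifies $\Y_{\calt_0}$ with the quotient of the twisted group $\G_{\calt_0}$ by a parabolic $k$-subgroup, which is rational by (F1).
\end{proof}

\subsection{The values of $c$}
It remains to show that $c$ is a reduced norm up to a constant. We do this by computing its order along divisors.

\begin{Lem}\label{Lem: anisotropic}
Let $L/k$ be a field extension which does not split $D$. Then no point of $\Y_\calt(L)$ lies in one of the linear subspaces $\PP(\fg_{r,\calt})$.
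\end{Lem}

\begin{proof}
Any such point is fixed by $\mu$. We first describe the stabilizers in $\rH$ of the geometric points $\eta$ of $\Y^\mu$. The tangent map $\fg\to T_\eta\Y$ of the orbit map is surjective and $\mu$-equivariant. Taking invariants and using (F2), we see that
\[
\Lie(\rH)=\fg_0\lra T_\eta(\Y^\mu)
\]
is surjective. Thus the orbit map $\rH\to\Y^\mu$ at $\eta$ is smooth. Consequently the stabilizers are smooth and the $\rH$-orbits in $\Y^\mu$ are open. The orbits are then also closed, hence projective, so the stabilizers are parabolic subgroups of $\rH$. They are proper subgroups: a point fixed by $\T$ is a line $[X_\al]$, and the Weyl group of $\rH$ fixes no root.

A point as in the statement would therefore give a proper parabolic $L$-subgroup of the twisted group $\rH_\calt$. The adjoint group of $\rH_\calt$ is $\PGL_1(D)\times\PGL_1(D')$. Since $[D_L]\neq 0$ and $[D'_L]=2[D_L]$, both $D_L$ and $D'_L$ are division algebras. This group thus has no proper parabolic $L$-subgroup.
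\end{proof}

\begin{Prop}\label{Prop: valuation}
Let $K/k$ be a field extension and let $v:K^\times\to\zz$ be a surjective valuation which is trivial on $k$. Assume that its residue field $L$ does not split $D$. Then $5$ divides $v(c(m))$ for every $m\in\M_\calt(K)$.
\end{Prop}

\begin{proof}
Suppose that $d=v(c(m))$ is prime to $5$. Then $K'=K[t]/(t^5-c(m))$ is a field. The valuation $v$ extends to $K'$ with $v(t)=d/5$, and the extension is totally ramified, so its residue field is again $L$. The point $m$ lifts to a point
\[
(e,x,t)\in(\tO_\calt\times\Gm)(K').
\]
For $0\leq r\leq 4$, the function $t^re^{(r)}$ is $\mu$-invariant, so it descends to $\M_\calt$. Its value at our point therefore lies in $\fg_{r,\calt}\otimes_kK$.

Choose a $k$-basis of $\fg_\calt$ adapted to the grading. The non-zero coordinates of $e^{(r)}$ have valuations in $-rd/5+\zz$, and these five cosets are distinct. The coordinates of $e$ of minimal valuation thus all belong to a single component $e^{(r)}$. Divide $e$ by one of these coordinates and reduce modulo the maximal ideal. Since $\Y_\calt$ is closed in $\PP(\fg_\calt)$ and defined over $k$, we obtain a point of $\Y_\calt(L)$ which lies in $\PP(\fg_{r,\calt})$. This contradicts Lemma \ref{Lem: anisotropic}.
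\end{proof}

\subsection{Stable rationality in degree five}

\begin{Thm}\label{Thm: main}
Let $D$ be a central division algebra of degree $5$ over a field $k$. Then $\SL_1(D)\times\A^{60}$ is $k$-rational.
\end{Thm}

\begin{proof}
By Proposition \ref{Prop: total}, we may write $K=k(\M_\calt)=k(t_1,\ldots,t_{60})$. Proposition \ref{Prop: valuation}, applied to the generic point of $\M_\calt$, shows that $c\in K^\times$ satisfies the hypothesis of Lemma \ref{Lem: polynomial}. Hence there are a constant $c_0\in k^\times$, a dense open subset $\Omega\subset\M_\calt$, and a morphism $g:\Omega\to\GL_1(D)$ such that
\[
c(m)=c_0\Nrd(g(m))\qquad\text{on }\Omega.
\]
Let $\M_0$ be the fiber of $c$ over $c_0$. Since $k$ is infinite and $\Omega$ is rational, there is a point $m\in\Omega(k)$. By \eqref{eqn: twisted semi-invariant}, the point $g(m)^{-1}\cdot m$ lies in $\M_0(k)$. Proposition \ref{Prop: fiber} now shows that $\M_0$ is rational.

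Finally, consider the morphism
\begin{align*}
\Omega\times\SL_1(D)&\lra\M_0\times\GL_1(D)\\
(m,s)&\longmapsto\left((g(m)s)^{-1}\cdot m,\ g(m)s\right).
\end{align*}
It is an isomorphism onto the open subset of pairs $(m_0,a)$ with $a\cdot m_0\in\Omega$, the inverse being $(m_0,a)\mapsto(a\cdot m_0,\,g(a\cdot m_0)^{-1}a)$. We conclude that
\[
\A^{60}\times\SL_1(D)\sim\M_0\times\GL_1(D)\sim\A^{59}\times\A^{25}.\qedhere
\]
\end{proof}

\section{Extensions and applications}\label{Section: applications}
In this last section, we complete the proof of Theorem \ref{Thm: main intro} and derive two consequences of Theorem \ref{Thm: main}.

\subsection{Composite degrees}
The following lemma reduces the stable rationality problem to algebras of prime power degree.

\begin{Lem}\label{Lem: coprime}
Let $D_1$ and $D_2$ be central simple $k$-algebras of coprime degrees $d_1$ and $d_2$, and set $D=D_1\otimes D_2$. Then
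\[
\SL_1(D)\times\A^{d_1^2+d_2^2-1}\sim\SL_1(D_1)\times\SL_1(D_2)\times\A^{d_1^2d_2^2}.
\]
\end{Lem}

\begin{proof}
For every extension $K/k$, we have
\begin{equation}\label{eqn: intersection}
\Nrd(D_K^\times)=\Nrd(D_{1,K}^\times)\cap\Nrd(D_{2,K}^\times).
\end{equation}
Indeed, a field which splits $D$ splits both factors, and this gives one inclusion. Conversely, if $b=\Nrd(a_1)=\Nrd(a_2)$, then $b^{d_2}=\Nrd(a_1\otimes 1)$ and $b^{d_1}=\Nrd(1\otimes a_2)$, so $b$ is a reduced norm from $D_K$.

Consider the groups
\[
Q=\GL_1(D_1)\times_{\Gm}\GL_1(D_2),\qquad Q'=Q\times_{\Gm}\GL_1(D),
\]
where the fiber products are taken along the reduced norms. The homomorphism $Q\to\PGL_1(D_1)\times\PGL_1(D_2)$ is surjective, with kernel $\{(s_1,s_2):s_1^{d_1}=s_2^{d_2}\}\simeq\Gm$. Thus $Q$ is rational of dimension $d_1^2+d_2^2-1$. The projection $Q'\to Q$ is an $\SL_1(D)$-torsor, and $Q'\to\GL_1(D)$ is an $\SL_1(D_1)\times\SL_1(D_2)$-torsor. By \eqref{eqn: intersection}, both are trivial at the generic point. Each side of the lemma is therefore birational to $Q'$.
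\end{proof}

\begin{Cor}\label{Cor: thirty}
Let $D$ be a central division $k$-algebra whose degree $d$ divides $30$. Then $\SL_1(D)\times\A^{60}$ is rational, and $\SL_n(D)$ is rational for every $n\geq 2$.
\end{Cor}

\begin{proof}
For $d\leq 3$ the group $\SL_1(D)$ is rational by Example \ref{Ex: small degree}, and the first assertion for $d=5$ is Theorem \ref{Thm: main}. In the other cases we apply Lemma \ref{Lem: coprime} to the primary decomposition of $D$. For $d=6$, it shows that $\SL_1(D)\times\A^{12}$ is rational. For $d=5d_2$ with $d_2\in\{2,3,6\}$, the right-hand side of the lemma is rational because $25d_2^2\geq 60+12$. The affine space on the left-hand side has dimension $24+d_2^2\leq 60$. This proves the first assertion.

The Gauss decomposition of matrices over $D$ gives
\[
\SL_n(D)\sim\A^{n(n-1)d^2}\times\GL_1(D)^{n-1}\times\SL_1(D)\sim\A^{(n^2-1)d^2}\times\SL_1(D).
\]
If $n\geq 2$ and $d\geq 5$, then $(n^2-1)d^2\geq 75$. The second assertion follows.
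\end{proof}

\subsection{Norm varieties}
Assume that $\mathrm{char}(k)\neq 5$. For a central simple algebra $D$ of degree $5$ and $b\in k^\times$, let $X(D,b)$ be the $\SL_1(D)$-torsor defined by $\Nrd=b$. Merkurjev and Suslin \cite[Theorem 12.2]{MS} proved that $X(D,b)$ has a point over an extension $K/k$ if and only if the class
\[
[D]\cup(b)\in H^3(k,\mu_5^{\otimes 2})
\]
vanishes over $K$.

\begin{Cor}\label{Cor: norm varieties}
Let $D_1$ and $D_2$ be central simple $k$-algebras of degree $5$, and let $b_1,b_2\in k^\times$. If $[D_1]\cup(b_1)$ and $[D_2]\cup(b_2)$ generate the same subgroup of $H^3(k,\mu_5^{\otimes 2})$, then $X(D_1,b_1)$ and $X(D_2,b_2)$ are stably birational over $k$.
\end{Cor}

\begin{proof}
Write $X_i=X(D_i,b_i)$. Each of these torsors has a point over the function field of the other, so
\[
X_1\times\SL_1(D_2)\sim X_1\times X_2\sim\SL_1(D_1)\times X_2.
\]
The groups $\SL_1(D_i)$ are either split or covered by Theorem \ref{Thm: main}, hence are stably rational.
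\end{proof}

\begin{Ex}
Suppose that $k$ contains a primitive fifth root of unity, and let $(a_1,a_2)$ denote the symbol algebra of degree $5$. Corollary \ref{Cor: norm varieties} shows that the stable birational type of $X((a_1,a_2),a_3)$ is symmetric in $a_1,a_2,a_3\in k^\times$.\qed
\end{Ex}

\subsection{Character varieties}
Let $\PGL_5$ act on $\SL_5^r$ by simultaneous conjugation. The quotient is the $\SL_5$-character variety of the free group on $r$ generators.

\begin{Cor}
For every $r\geq 2$, the field $\cc(\SL_5^r)^{\PGL_5}$ is stably rational over $\cc$.
\end{Cor}

\begin{proof}
The group $\PGL_5$ acts generically freely on $\SL_5^r$, and also on the space $M_5^2$ of pairs of matrices. Consider the field
\[
F=\cc(\SL_5^r\times M_5^2)^{\PGL_5}.
\]
By the no-name lemma \cite{CTS}, $F$ is purely transcendental over $\cc(\SL_5^r)^{\PGL_5}$. On the other hand, let $K=\cc(M_5^2)^{\PGL_5}$ and let $D$ be the generic division algebra of degree $5$, whose center is $K$. Then $F$ is the function field of the $K$-variety $\SL_1(D)^r$, so it is stably rational over $K$ by Theorem \ref{Thm: main}. Finally, $K$ is stably rational over $\cc$ by \cite[Theorem 1]{BL}.
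\end{proof}

\begin{thebibliography}{CSUW01}

\bibitem[ABGV11]{ABGV}
A.~Auel, E.~Brussel, S.~Garibaldi, and U.~Vishne.
Open problems on central simple algebras.
\emph{Transform. Groups}, 16:219--264, 2011.

\bibitem[Bel26]{Bel}
P.~Belmans.
The generic division algebra of degree 5 has rational center.
arXiv:2612.01836, 2026.

\bibitem[BLB91]{BL}
C.~Bessenrodt and L.~Le Bruyn.
Stable rationality of certain $\mathrm{PGL}_n$-quotients.
\emph{Invent. Math.}, 104:179--199, 1991.

\bibitem[Bor91]{Bor}
A.~Borel.
\emph{Linear algebraic groups}.
Second edition, Springer, 1991.

\bibitem[BVdB26]{BV}
P.~Belmans and M.~Van den Bergh.
Division algebras of degree 5 are cyclic.
arXiv:2612.05994, 2026.

\bibitem[CGP15]{CGP}
B.~Conrad, O.~Gabber, and G.~Prasad.
\emph{Pseudo-reductive groups}.
Second edition, Cambridge University Press, 2015.

\bibitem[Che94]{Che}
V.~I. Chernousov.
A remark on the (mod 5)-Serre invariant for groups of type $E_8$.
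\emph{Math. Notes}, 56:730--733, 1994.

\bibitem[CK00]{CK}
A.~Cortella and B.~Kunyavski\u{\i}.
Rationality problem for generic tori in simple groups.
\emph{J. Algebra}, 225:771--793, 2000.

\bibitem[CP98]{CP}
V.~I. Chernousov and V.~P. Platonov.
The rationality problem for semisimple group varieties.
\emph{J. Reine Angew. Math.}, 504:1--28, 1998.

\bibitem[CSUW01]{CSUW}
A.~M. Cohen, A.~Steinbach, R.~Ushirobira, and D.~Wales.
Lie algebras generated by extremal elements.
\emph{J. Algebra}, 236:122--154, 2001.

\bibitem[CTS07]{CTS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group).
In \emph{Algebraic groups and homogeneous spaces}, pages 113--186. Tata Inst. Fund. Res., 2007.

\bibitem[Fis08]{Fis}
T.~Fisher.
The invariants of a genus one curve.
\emph{Proc. Lond. Math. Soc. (3)}, 97:753--782, 2008.

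\bibitem[Gil09]{Gil}
P.~Gille.
Le probl\`eme de Kneser--Tits.
\emph{Ast\'erisque}, 326:39--81, 2009.

\bibitem[GS17]{GS}
P.~Gille and T.~Szamuely.
\emph{Central simple algebras and Galois cohomology}.
Second edition, Cambridge University Press, 2017.

\bibitem[KM13]{KM13}
N.~A. Karpenko and A.~S. Merkurjev.
On standard norm varieties.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 46:175--214, 2013.

\bibitem[KM14]{KM14}
N.~A. Karpenko and A.~S. Merkurjev.
Motivic decomposition of compactifications of certain group varieties.
arXiv:1402.5520, 2014.

\bibitem[LB95]{LB}
L.~Le Bruyn.
Generic norm one tori.
\emph{Nieuw Arch. Wisk. (4)}, 13:401--407, 1995.

\bibitem[LR25]{LR}
J.~Laga and B.~Romano.
Families of curves in Vinberg representations.
arXiv:2508.09607, 2025.

\bibitem[Mer93]{Mer93}
A.~S. Merkurjev.
Generic element in $SK_1$ for simple algebras.
\emph{$K$-Theory}, 7:1--3, 1993.

\bibitem[Mer96]{Mer96}
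A.~S. Merkurjev.
$R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 84:189--213, 1996.

\bibitem[Mer06]{Mer06}
A.~S. Merkurjev.
The group $SK_1$ for simple algebras.
\emph{$K$-Theory}, 37:311--319, 2006.

\bibitem[MS82]{MS}
A.~S. Merkurjev and A.~A. Suslin.
$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 46:1011--1046, 1982.

\bibitem[Pla76]{Pla}
V.~P. Platonov.
The Tannaka--Artin problem and reduced $K$-theory.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 40:227--261, 1976.

\bibitem[Pre26]{SK}
Suslin's conjecture on the group $SK_1$ of a central simple algebra.
Preprint, arXiv:2612.28954, 2026.

\bibitem[SS11]{SS}
V.~V. Serganova and A.~N. Skorobogatov.
Adjoint representation of $E_8$ and del Pezzo surfaces of degree 1.
\emph{Ann. Inst. Fourier}, 61:2337--2360, 2011.

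\bibitem[Sus91]{Sus}
A.~A. Suslin.
$SK_1$ of division algebras and Galois cohomology.
In \emph{Algebraic $K$-theory}, Adv. Soviet Math. 4, pages 75--99. Amer. Math. Soc., 1991.

\bibitem[Vin76]{Vin}
\`E.~B. Vinberg.
The Weyl group of a graded Lie algebra.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 40:488--526, 1976.

\bibitem[Vos98]{Vos}
V.~E. Voskresenski\u{\i}.
\emph{Algebraic groups and their birational invariants}.
Transl. Math. Monogr. 179, Amer. Math. Soc., 1998.

\bibitem[Wan50]{Wang}
S.~Wang.
On the commutator group of a simple algebra.
\emph{Amer. J. Math.}, 72:323--334, 1950.

\end{thebibliography}
\end{document}
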